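\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,natbib,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\E}{\mathcal{E}}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{Cubature of Asymptotic Efficiency One\\by Transport of Nodes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A cubature node on a surface carries three parameters, so one expects $D/3$ nodes to suffice for $D$ moment conditions. We prove that this count, McLaren's efficiency one, is asymptotically attained with positive weights and interior nodes. Rules of degree $t$ exist with $(1/3+o(1))t^2$ nodes on the sphere and $(1/6+o(1))t^2$ nodes on the disk, triangle and square, whereas Gaussian product rules need $t^2/2$ and $t^2/4$. The result holds for every smooth positive density and on every closed Riemannian surface, and the constant is optimal for generic densities. The proof enforces moment conditions by moving points, as in Schennach and Starck's optimally-transported method of moments. As an application, we write $(x^2+y^2+z^2)^k$ as a sum of $(2/3+o(1))k^2$ powers of real linear forms.
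\end{abstract}

\section{Introduction}

Cubature rules are a basic tool of numerical integration. Given a measure $\mu$ on a two-dimensional domain and the space $V_t$ of polynomials of degree at most $t$, a \emph{positive rule of degree $t$} consists of interior nodes $x_i$ and weights $w_i>0$ such that
\begin{equation}\label{eqrule}
\sum_{i=1}^N w_if(x_i)=\int f\,d\mu\qquad\text{for all }f\in V_t.
\end{equation}
The central question is how small $N$ can be in relation to $D_t=\dim V_t$. On an interval, Gaussian quadrature uses two parameters per node and wastes none. The corresponding target on a surface is $N\approx D_t/3$, and \citet{mclaren} accordingly measured rules on the sphere by their \emph{efficiency} $D_t/(3N)$.

Computation has long suggested that efficiency one can be approached. Rules close to it have been found, one degree at a time, on the sphere (\citet{lebedev}, \citet{ahrens}) and on the triangle and square (\citet{xiao}). Existence theorems have lagged behind. For general measures, \citet{tchakaloff} gives $N\le D_t$, and \citet{riener} give $(3/4+o(1))D_t$ nodes in the plane, not necessarily inside the domain. For the uniform measure on the sphere, disk, triangle or square, Gaussian product rules have $(1/2+o(1))D_t$ nodes (\citet{stroud}). To our knowledge, their efficiency of $2/3$ is the best limiting value previously proved in any of these four cases.

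We prove that $(1/3+o(1))D_t$ nodes suffice, for every smooth positive density (Theorem \ref{thmain}). For generic densities, no smaller constant is possible (Theorem \ref{thlower}).

Our starting point comes from econometrics. \citet{ss} deal with a sample that fails a set of moment conditions by moving its points, rather than reweighting them. The least costly displacement is the gradient of a linear combination of the moment functions, so the problem reduces to finding one Lagrange multiplier. They also suggest combining displacement with reweighting. In cubature, reweighting alone uses one parameter per node and leads to Tchakaloff's count, while the combination uses all three.

The difficulty is to find a configuration from which this correction can start. It must nearly satisfy (\ref{eqrule}), and its $3N$ parameters must act almost independently. Generic configurations lack the first property, while symmetric ones tend to lack the second. We start from a hexagonal lattice, which has both properties but too few nodes to control all the moments. We then add layers of progressively lighter nodes, arranged so that almost no parameter is wasted.

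Section \ref{seccorr} defines the correction and explains how layers are combined. Section \ref{secasym} solves a flat version of the problem and transfers the solution to surfaces and planar domains. A discussion and an application to sums of powers follow. All proofs are in the Appendix.

\section{The correction}\label{seccorr}

\subsection{Definition}

Let $V$ be a finite-dimensional space of smooth real functions on $\R^2$. A \emph{rule} is a finite family of nodes $x_i$ with weights $w_i>0$. It \emph{represents} a linear functional $I$ on $V$ if $\sum_iw_if(x_i)=I(f)$ for all $f\in V$.

If a rule fails to represent $I$, we may replace $w_i$ by $w_i(1+\alpha_i)$ and $x_i$ by $x_i+\beta_i$, at cost $\sum_iw_i(\alpha_i^2+|\beta_i|^2)$. Minimizing this cost under the linearized moment conditions gives
\begin{equation}\label{eqfoc}
\alpha_i=\lambda(x_i),\qquad \beta_i=\nabla\lambda(x_i),
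\end{equation}
where the multiplier $\lambda\in V$ solves $\E(\lambda,f)=I(f)-\sum_iw_if(x_i)$ for all $f\in V$, with
\begin{equation}\label{eqgram}
\E(\lambda,f)=\sum_iw_i\bigl(\lambda(x_i)f(x_i)+\nabla\lambda(x_i)\cdot\nabla f(x_i)\bigr).
\end{equation}
The gradient part of this form is the matrix $\hat{\mathbb E}[HH']$ of \citet{ss}. Every small error can be corrected when $\E$ is positive definite, a property that we name as follows.

\begin{definition}
A function $f$ is \emph{singular} at $x$ if $f(x)=0$ and $\nabla f(x)=0$. A rule is \emph{regular} on $V$ if no nonzero $f\in V$ is singular at all of its nodes.
\end{definition}

\subsection{Implementation}

A rule that is not regular can still absorb, to first order, any error that vanishes on the null space of $\E$. New nodes of small weight therefore only need to balance one another on that null space. This allows a regular rule to be assembled from finite sets $X_0,\dots,X_m$, which we call layers. Put
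\[
W_0=V,\qquad W_{j+1}=\{f\in W_j: f\text{ is singular at every point of }X_j\}.
\]

\begin{assumption}\label{asslayers}
(i) With suitable positive weights, $X_0$ represents $I$ on $V$. (ii) For $1\le j\le m$, with suitable positive weights, $X_j$ represents zero on $W_j$. (iii) $W_{m+1}=\{0\}$.
\end{assumption}

Once the nodes are specified, all three conditions are questions of linear algebra and linear programming. The nonlinear work is done by the next result.

\begin{proposition}\label{proplayers}
Under Assumption \ref{asslayers}, $I$ is represented on $V$ by a regular rule with at most $\sum_j|X_j|$ nodes.
\end{proposition}

\section{Asymptotics}\label{secasym}

At scale $1/t$, a polynomial of degree $t$ resembles a function on the plane whose Fourier transform is confined to a fixed set. We treat this flat situation first.

\subsection{Flat limit}

Only two frequency sets are needed. The second serves for the square, and the first for all other domains.

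\begin{assumption}\label{assband}
$K$ is the open disk $\{|k|<1\}$ or the open diamond $\{|k_1|+|k_2|<1\}$.
\end{assumption}

We write $|K|$ for area and $e_k(x)=e^{ik\cdot x}$. For a lattice $H\subset\R^2$ of covolume $\det H$, let $V(H)$ be the space of real trigonometric polynomials with frequencies in $H\cap K$. For a fine lattice, its dimension is about $|K|/\det H$. The \emph{mean} of a trigonometric polynomial is its constant term.

\begin{theorem}\label{thflat}
Under Assumption \ref{assband}, for every large even integer $R$ there is a lattice $H$, with covering radius $O(1/R)$ and $\det H\asymp R^{-2}$, such that the mean is represented on $V(H)$ by a regular rule with at most
\[
\frac{|K|}{3\det H}+O(R)
\]
nodes.
\end{theorem}

For the diamond, a lattice rule suffices. For the disk, the hexagonal rule leaves a null space with three components, whose frequencies fill three congruent lenses. The identity
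\[
\pi=3\cdot\frac{\sqrt3}{2}+3\Bigl(\frac{\pi}{3}-\frac{\sqrt3}{2}\Bigr)
\]
divides the area of the disk between the parameters of the hexagonal rule and these lenses. We remove the first component with one family of new nodes and the second with another, using two parameters per node. The third parameters of the two families then remove all but $O(R)$ dimensions of the last component.

Repeating the rule periodically gives a statement that can be localized. Let $\hat g(k)=\int g\,e_{-k}$ and $T(g)=\sup_{k\notin K}(1+|k|)^4|\hat g(k)|$.

\begin{corollary}\label{corflat}
For every $\varepsilon>0$ there are a periodic set $Y\subset\R^2$ of density at most $(1+\varepsilon)|K|/(12\pi^2)$, periodic weights $w_y>0$ and a constant $C$ such that, for all $g\in C_c^\infty(\R^2)$,
\begin{align}
\Bigl|\sum_{y\in Y}w_yg(y)-\int g\Bigr|&\le C\,T(g),\label{eqexact}\\
\|g\|_\infty&\le C\sum_{y\in Y}\bigl(|g(y)|+|\nabla g(y)|\bigr)+C\,T(g).\label{eqstable}
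\end{align}
\end{corollary}

\subsection{Asymptotics on surfaces and planar domains}

We now return to (\ref{eqrule}), beginning with the domains covered.

\begin{assumption}\label{assdomain}
Either (i) $\X$ is a smooth closed connected Riemannian surface and $V_t$ is spanned by the real eigenfunctions of $-\Delta$ with eigenvalue at most $t(t+1)$, or (ii) $\X$ is a closed disk, triangle or square in $\R^2$ and $V_t$ consists of the polynomials of total degree at most $t$.
\end{assumption}

On the unit sphere, case (i) gives the polynomials of degree at most $t$. In all cases $D_t/t^2$ tends to a limit $\Lambda$. It equals $\operatorname{area}(\X)/(4\pi)$ in case (i), by Weyl's law, and $1/2$ in case (ii).

\begin{assumption}\label{assdensity}
$d\mu=\omega\,dx$, where $dx$ is area and $\omega\in C^\infty(\X)$ is strictly positive.
\end{assumption}

No symmetry or product structure is required of $\omega$. The link with the flat problem is the following lemma, in which $K$ is the diamond for the square and the disk otherwise, and $\X^\circ$ is the interior of $\X$.

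\begin{lemma}\label{lemcharts}
Under Assumption \ref{assdomain}, let $\varepsilon>0$ and let $F\subset\X^\circ$ be compact. Then $F$ is covered by finitely many charts $\Phi_j:U_j\to\X^\circ$, with $U_j\subset\R^2$ open, such that $|K|\sum_j|U_j|\le(1+\varepsilon)4\pi^2\Lambda$ and such that, for all $\chi\in C_c^\infty(U_j)$, $A>0$ and large $t$,
\[
\bigl|\widehat{\chi\cdot(f\circ\Phi_j)}(k)\bigr|\le C_{\chi,A}|k|^{-A}\|f\|_\infty\qquad(f\in V_t,\ k\notin tK).
\]
\end{lemma}

We place the set $t^{-1}Y$ in each chart and join the pieces with a partition of unity. By (\ref{eqexact}), the moment errors decay faster than any power of $t$. By (\ref{eqstable}), the inverse of $\E$ grows at most polynomially. Iterating the correction (\ref{eqfoc}) then yields our main result.

\begin{theorem}\label{thmain}
Under Assumptions \ref{assdomain} and \ref{assdensity}, the least number $N_t(\mu)$ of nodes in a rule satisfying (\ref{eqrule}), with positive weights and nodes in $\X^\circ$, obeys
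\[
N_t(\mu)\le\Bigl(\frac13+o(1)\Bigr)D_t\qquad(t\to\infty).
\]
\end{theorem}

The usual parameter count shows that the constant cannot be lowered in this generality.

\begin{theorem}\label{thlower}
Under Assumption \ref{assdomain}, for a residual set of strictly positive $\omega\in C^\infty(\X)$, we have $N_t(\mu)\ge D_t/3$ for all positive integers $t$. For these densities, $N_t(\mu)/D_t\to1/3$.
\end{theorem}

\section{Discussion and extensions}

Theorem \ref{thmain} is asymptotic. It gives no rate for the $o(1)$ term and does not assert that exactly $\lceil D_t/3\rceil$ nodes suffice. Theorem \ref{thlower} concerns generic densities, so the uniform measure might admit still smaller rules. Special measures can indeed do better: the Chebyshev weight on the square has rules with $(1/4+o(1))D_t$ nodes (\citet{morrow}).

Our weights are very unequal, and the method does not address equal-weight spherical designs. For these, \citet{brv} proved the optimal order $t^2$. Explicit constants are recent: $54t^2$ in \citet{xuxu}, and $(4/(\pi\sqrt3)+o(1))t^2$ in \citet{recent}. The count $(1/2+o(1))t^2$ conjectured by \citet{hardin} is the equal-weight analogue of Theorem \ref{thmain}.

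Several ingredients have classical antecedents. Hexagonal sampling for a circular band goes back to \citet{petersen}. Removing one line at a time from an interpolation problem is the method of \citet{radon}. A related method underlies the theorem of \citet{ah}, which confirms the parameter count for generic forms of high degree, but with complex nodes and weights. Our Lemma \ref{lemarcs} has the form of the rank formula associated with the theorem of \citet{rado}, with the extra requirement that the chosen elements be consecutive. Its proof is akin to the invariance arguments of \citet{tbc}. Newton-type verification of nearly exact rules was used by \citet{chen}.

\section{Application}

\citet{reznick} and \citet{lyubich} showed that positive rules on projective space correspond to representations of powers of a quadratic form as sums of powers of linear forms, and to isometric embeddings between $\ell_p$ spaces. In three variables, product rules give $k^2+O(k)$ summands for the $k$th power. Theorem \ref{thmain} removes a third of them.

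\begin{corollary}\label{corwaring}
The form $(x^2+y^2+z^2)^k$ is a sum of $N\le(2/3+o(1))k^2$ $2k$-th powers of real linear forms. Equivalently, $\ell_2^3$ embeds isometrically in $\ell_{2k}^N$.
\end{corollary}

Table \ref{tab} collects the leading terms for uniform measures.

\begin{table}[ht]
\centering
\caption{Leading terms of node counts}\label{tab}
\medskip
\begin{tabular}{|l|c|c|c|}
\hline
Domain & Conditions & Product rules & Theorem \ref{thmain}\\ \hline
Sphere & $t^2$ & $t^2/2$ & $t^2/3$\\
Disk, triangle, square & $t^2/2$ & $t^2/4$ & $t^2/6$\\
Projective plane, $t=2k$ & $2k^2$ & $k^2$ & $2k^2/3$\\ \hline
\end{tabular}
\end{table}

\section{Conclusion}

When nodes are moved as well as reweighted, asymptotically all three parameters of each node can be put to use while the weights stay positive. This establishes asymptotic efficiency one on closed surfaces and on the standard planar domains, and determines the leading term of the minimal number of nodes for generic smooth densities.

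\appendix

\section{Proofs}

\subsection{Combining layers}

\begin{proof}[Proof of Proposition \ref{proplayers}]
Consider first two rules. Suppose the first represents a functional $I$ on a space $V$, let $W$ be the space of $f\in V$ singular at all its nodes, and suppose the second represents zero on $W$ and is regular on $W$. Let $F(p),G(q)\in V^*$ be the functionals obtained when the nodes and weights of the two rules are perturbed by vectors $p$ and $q$.

The range of $DF(0)$ is spanned by values and first derivatives at the nodes of the first rule, so it is the annihilator $W^\perp$. Since $G(0)\in W^\perp$, there is $p_0$ with $DF(0)p_0=-G(0)$. Since the second rule is regular on $W$, the ranges of $DF(0)$ and $DG(0)$ together span $V^*$. The map
\[
(\eta,p,q)\mapsto\frac{F(\eta p)-I}{\eta}+G(q)
\]
extends smoothly to $\eta=0$ and vanishes at $(0,p_0,0)$. Its derivative in $(p,q)$ is $(DF(\eta p),DG(q))$, which is onto at that point. By the implicit function theorem, for small $\eta>0$ there is $(p,q)$ close to $(p_0,0)$ with $F(\eta p)+\eta G(q)=I$. The weights remain positive and the derivative remains onto. The combined rule thus represents $I$ and is regular on $V$.

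By Assumption \ref{asslayers}(iii), $X_m$ is regular on $W_m$. For $j=m-1,\dots,0$, apply the above to the space $W_j$, with $X_j$ as the first rule and the rule already constructed on $W_{j+1}$ as the second. The functional is zero for $j\ge1$ and $I$ for $j=0$.
\end{proof}

\subsection{Flat limit}

We use two lemmas. The first concerns vectors arranged in rows.

\begin{lemma}\label{lemarcs}
Let $\xi_{\rho,j}$ be vectors indexed by finitely many rows $\rho$ and by $j\in\Z$, periodic in $j$. Suppose that replacing $j$ by $j+1$ in any single row does not affect whether a subfamily is linearly independent. Then, for any integers $n_\rho\ge0$, there is a set $J$ of rows such that
\[
\rank\{\xi_{\rho,j}:0\le j<n_\rho\}\ge\rank\{\xi_{\rho,j}:\rho\in J,\ j\in\Z\}+\sum_{\rho\notin J}n_\rho.
\]
\end{lemma}

\begin{proof}
Choose $n'_\rho\le n_\rho$, maximal in the componentwise order, such that the family $B=(\xi_{\rho,j})_{0\le j<n'_\rho}$ is independent. Suppose $n'_\rho<n_\rho$. Then $B$ together with $\xi_{\rho,n'_\rho}$ contains a minimal dependent family $Z$, which includes $\xi_{\rho,n'_\rho}$. Let $J_\rho$ be the set of rows that $Z$ meets, and let $S_\rho$ be the span of the members of $B$ in these rows. Then $Z\subset S_\rho$.

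Fix $\rho'\in J_\rho$, and let $j_0\le j_1$ be the extreme indices of $Z$ in that row. All $\xi_{\rho',j}$ with $j_0\le j\le j_1$ lie in $S_\rho$. Shifting row $\rho'$ by $l\ge1$ turns $Z$ into another minimal dependent family. This expresses $\xi_{\rho',j_1+l}$ through the vectors $\xi_{\rho',j}$ with $j_0+l\le j<j_1+l$ and the members of $Z$ in other rows. By induction on $l$ and periodicity, all of row $\rho'$ lies in $S_\rho$.

Let $J$ be the union of the sets $J_\rho$. The full rows in $J$ have rank $\sum_{\rho\in J}n'_\rho$, and $n'_\rho=n_\rho$ outside $J$. The right side of the asserted inequality is therefore the cardinality of $B$.
\end{proof}

The second compares two profiles of a lens. With $S(x)=\sqrt{1-x^2}$ and $|\tau|\le1/4$, put
\[
\ell(\tau)=S(\tfrac34-\tau)+S(\tfrac34+\tau)-\tfrac{\sqrt3}{2},\qquad
\tilde\ell(\tau)=2S(\tfrac14-\tau)+2S(\tfrac14+\tau)-2\sqrt3.
\]
Both functions are even, concave and nonnegative. Direct integration shows that both have integral $A_0=\pi/3-\sqrt3/2$.

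\begin{lemma}\label{lemprofile}
For every $u\ge0$, $\int(\tilde\ell-u)_+\le\int(\ell-u)_+$.
\end{lemma}

\begin{proof}
The function $-S''(x)=(1-x^2)^{-3/2}$ is convex and increasing on $[0,1)$. Hence
\[
\ell''\le-2(16/7)^{3/2}<-6.9,\qquad \tilde\ell''\ge-4(4/3)^{3/2}>-6.2.
\]
So $\ell-\tilde\ell$ is even and concave, with integral zero. Its integral over any interval centered at $0$ is therefore nonnegative. The set $P=\{\tilde\ell>u\}$ is such an interval or is empty, and $\int_P(\tilde\ell-u)\le\int_P(\ell-u)\le\int(\ell-u)_+$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thflat}]
We allow complex coefficients throughout. This is harmless because all nodes and weights are real.

\emph{Step 1: the lattice layer.} Let $L\subset H$ be lattices with $L\cap K=\{0\}$. Put
\[
\Pi=\{x:e_k(x)=1\text{ for all }k\in H\},
\]
and let $X_0$ be a set of representatives modulo $\Pi$ of the points where $e_k=1$ for all $k\in L$. These points form a group of order $[H:L]$ with character group $H/L$. With equal weights, $X_0$ represents the mean on $V(H)$. A polynomial $\sum f_ke_k$ is singular on $X_0$ exactly when
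\begin{equation}\label{eqcoset}
\sum f_k=0\quad\text{and}\quad\sum f_kk=0\qquad\text{on each coset of }L.
\end{equation}

For the diamond, use the coordinates $(k_1+k_2,k_1-k_2)$, in which $K=(-1,1)^2$. Let $L$ be generated by $(1,\pm2/3)$ and let $H=L/R$. Then $L\cap K=\{0\}$ and $\det L=|K|/3$. A coset meets $K$ in at most one point at each of at most three consecutive heights. If there are three points, the outer two have the same first coordinate and the middle one does not. The points are thus affinely independent, and (\ref{eqcoset}) shows that $X_0$ is regular. This proves the theorem for the diamond.

For the disk, put
\[
a=(\tfrac12,\tfrac{\sqrt3}2),\quad b=(\tfrac12,-\tfrac{\sqrt3}2),\quad c=a+b,\quad L=\Z a+\Z b,\quad h=\sqrt3/R.
\]
Let $H$ have basis $h_2=(0,h)$ and $h_1=(a-h_2)/R$. Then $a=Rh_1+h_2$ and $b=Rh_1+(1-R)h_2$ are primitive in $H$. Moreover, $[H:L]=R^2$, $\det H=h/(2R)$, and the covering radius is $O(1/R)$.

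\emph{Step 2: the null space.} A coset of $L$ is the vertex set of a tiling by unit equilateral triangles. Take a closed tile containing the origin. A vertex at distance less than $1$ from this tile is one of its vertices or the reflection of one in the opposite side. The three reflections are at mutual distance $2$, so at most one lies in $K$. Hence the coset meets $K$ in a subset of the vertices of a rhombus made of two tiles. Equations (\ref{eqcoset}) have a nonzero solution only when all four vertices are present, and it is then unique up to scale.

Write $\sigma_\gamma(x)=\sin(\gamma\cdot x/2)$ for $\gamma\in\{a,b,c\}$, and let $\gamma^\perp$ be a unit vector orthogonal to $\gamma$. If the rhombus has short diagonal $\gamma$ and center $p$, the solution is $e_p$ times the other two sines, and $p$ belongs to
\[
P_\gamma=(H+\gamma/2)\cap E_\gamma,\qquad E_\gamma=\bigl\{p:|p\pm\tfrac{\sqrt3}2\gamma^\perp|<1\text{ for both signs}\bigr\}.
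\]
Every $f\in V(H)$ singular on $X_0$ therefore has the form
\begin{equation}\label{eqnull}
f=\sigma_b\sigma_cg_a+\sigma_a\sigma_cg_b+\sigma_a\sigma_bg_c,\qquad g_\gamma\in\operatorname{span}\{e_p:p\in P_\gamma\}.
\end{equation}

As $R$ is even, $\kappa=2Rp_1$ is an integer for all these $p$. We call it the \emph{column} of $p$. Each column of $P_\gamma$ is a vertical progression of step $h$. The lenses $E_a$ and $E_b$ lie in $|p_1|<1/4$ and have vertical chords of length $\ell(p_1)$. Hence the number $d_{\gamma,\kappa}$ of points of $P_\gamma$ in column $\kappa$ satisfies
\begin{equation}\label{eqd}
\bigl|d_{\gamma,\kappa}-h^{-1}\ell(\kappa/2R)\bigr|\le1\qquad(\gamma\in\{a,b\},\ |\kappa|<R/2),
\end{equation}
and the other columns are empty. The lens $E_c$ lies in $|p_1|<1/2$ and has chords of length $2S(p_1)-\sqrt3$. Hence the number $M_\kappa$ of points of $P_c$ whose column is congruent to $\kappa$ modulo $R$ satisfies
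\begin{equation}\label{eqM}
\bigl|M_\kappa-h^{-1}\tilde\ell(\kappa/2R-1/4)\bigr|\le2\qquad(0\le\kappa<R).
\end{equation}
We also record that
\begin{equation}\label{eqdistinct}
p\mapsto p\cdot\gamma^\perp\text{ is injective on }P_c\qquad(\gamma\in\{a,b\}).
\end{equation}
Indeed, two points with the same image differ by a vector of $H$ parallel to $\gamma$, which is an integer multiple of $\gamma$ by primitivity. But $E_c\subset\{|p|<1/2\}$ and $|\gamma|=1$.

\emph{Step 3: the rows.} We introduce a row $\rho=(\gamma,r)$ for each $\gamma\in\{a,b\}$ and each $r\ge1$ such that $d_{\gamma,\kappa}>2(r-1)$ for some $\kappa$. There are $O(R)$ rows. Put
\[
m_\rho=\max\{|\kappa|:d_{\gamma,\kappa}>2(r-1)\},\qquad n_\rho=2m_\rho+2\le R.
\]
With $s=(4\pi,0)$ and $y_\rho=\tau_\rho\gamma^\perp$, the nodes of the row are
\[
y_\rho+js,\qquad 0\le j<n_\rho.
\]
The real numbers $\tau_\rho$ will be chosen outside a null set. In particular, we require that $\sigma_c(y_\rho)\ne0$ and that the second coordinates of the $y_\rho$ be distinct modulo $2\pi/h$.

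Since $\ell$ is even and decreases in $|\tau|$, (\ref{eqd}) shows that $2m_\rho+1$ is at most the number of $|\kappa|<R/2$ with $h^{-1}\ell(\kappa/2R)+1>2(r-1)$. Summing over $r$ and both values of $\gamma$ gives
\begin{equation}\label{eqcount}
\sum_\rho n_\rho\le\sum_{|\kappa|<R/2}h^{-1}\ell(\kappa/2R)+O(R)=\frac{A_0}{\det H}+O(R).
\end{equation}

Each row is a layer. We take the rows $(a,r)$ in increasing order of $r$, followed by the rows $(b,r)$. For $f$ as in (\ref{eqnull}), write
\[
g_a(x)=\sum_\kappa e^{i\kappa x_1/2R}G_\kappa(x_2).
\]
Each $G_\kappa$ is an exponential times a polynomial of degree less than $d_{a,\kappa}$ in $e^{ihx_2}$. We prove by induction on $r$ that if $f$ is singular on rows $(a,1),\dots,(a,r)$, then every $G_\kappa$ has a double zero at the height of each of these rows. Along the way we verify Assumption \ref{asslayers}(ii).

Let $\rho=(a,r)$ and $m=m_\rho$, and suppose that $f$ is singular on the preceding rows. By the induction hypothesis, $G_\kappa=0$ whenever $d_{a,\kappa}\le2(r-1)$, and so whenever $|\kappa|>m$. Thus $g_a(y_\rho+js)$ is a trigonometric polynomial of degree at most $m$ in $\theta_j=2\pi j/R$. Every such polynomial $Q$ satisfies
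\[
\sum_{j=0}^{2m+1}\frac{Q(\theta_j)}{\prod_{l\ne j}\sin((\theta_j-\theta_l)/2)}=0,
\]
where $l$ also ranges over $0,\dots,2m+1$. This is the vanishing of the divided difference of order $2m+1$ of $e^{im\theta}Q(\theta)$, a polynomial of degree at most $2m$ in $e^{i\theta}$. The coefficients alternate strictly in sign. On the other hand, $a\cdot s=b\cdot s=2\pi$ and $a\cdot y_\rho=0$, so $\sigma_a$ vanishes at the nodes and
\[
f(y_\rho+js)=(-1)^j\sigma_c(y_\rho)^2\,g_a(y_\rho+js).
\]
The absolute values of the coefficients are therefore positive weights, independent of $f$, with which the row annihilates $f$.

Suppose now that $f$ is singular on row $\rho$ as well. On the line through a node in direction $a^\perp$ we have $\sigma_a=0$, and so $f=\sigma_b\sigma_cg_a$. Hence $g_a$ and $\partial_{a^\perp}g_a$ vanish at all $2m+2$ nodes. Both are trigonometric polynomials of degree at most $m$ in $\theta_j$, so all their coefficients vanish. As $a^\perp$ is not horizontal, $G_\kappa=G'_\kappa=0$ at the height of the row. This completes the induction.

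After the last row $(a,r)$ we have $g_a=0$. The same argument applies to the rows $(b,r)$. A function singular on $X_0$ and on all rows is therefore $\sigma_a\sigma_bg_c$. At each row node, one of $\sigma_a,\sigma_b$ has a simple zero and the other is nonzero. So $g_c$ vanishes at all row nodes.

\emph{Step 4: the third component.} We show that the functions $g_c$ with this property form a space of dimension $O(R)$. Consider the vectors
\[
\xi_{\rho,j}=\bigl(e_p(y_\rho+js)\bigr)_{p\in P_c},
\]
which have period $R$ in $j$. Their minors are analytic in the $\tau_\rho$. Choose the $\tau_\rho$ so that every minor that is not identically zero is nonzero.

Let $\gamma\in\{a,b\}$. By primitivity there is $v\in\Pi$ with $\gamma\cdot v=2\pi=\gamma\cdot s$, so $s-v$ is a multiple of $\gamma^\perp$. Translation by $v$ multiplies all $e_p$, $p\in P_c$, by the same sign. Up to that sign, replacing $j$ by $j+1$ in row $\rho$ amounts to translating the variable $\tau_\rho$. This does not change which minors vanish identically, so Lemma \ref{lemarcs} applies. Let $J$ be the set it provides, and put $q=|J|$.

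By the discrete Fourier transform in $j$, a full row spans the same space as the restrictions of $\xi_{\rho,0}$ to the $R$ classes of columns modulo $R$. By (\ref{eqdistinct}), the restrictions to class $\kappa$ span $\mathbb C^{M_\kappa}$ as $\tau_\rho$ varies. Choosing the $\tau_\rho$ successively, we see that $q$ rows have generic rank $\min(q,M_\kappa)$ on that class. So the full rows in $J$ have rank $\sum_\kappa\min(q,M_\kappa)$, and the dimension in question is at most
\begin{equation}\label{eqcorank}
\sum_{0\le\kappa<R}(M_\kappa-q)_+-\sum_{\rho\notin J}n_\rho.
\end{equation}

Say that row $(\gamma,r)$ \emph{serves} $\kappa$ if $d_{\gamma,\kappa}>2(r-1)$. Row $\rho$ serves at most $n_\rho$ values, and each $\kappa$ is served by at least $(d_{a,\kappa}+d_{b,\kappa})/2$ rows. Hence
\[
\sum_{\rho\notin J}n_\rho\ge\sum_\kappa\Bigl(\frac{d_{a,\kappa}+d_{b,\kappa}}2-q\Bigr)_+.
\]
Insert (\ref{eqd}) and (\ref{eqM}), and compare the sums with integrals. The integrands have variation bounded uniformly in $q$, so (\ref{eqcorank}) is at most
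\[
\frac{2R}{h}\Bigl(\int(\tilde\ell-hq)_+-\int(\ell-hq)_+\Bigr)+O(R).
\]
By Lemma \ref{lemprofile}, this is at most $O(R)$.

\emph{Step 5: the last layer.} By (\ref{eqdistinct}), no nonzero $g_c$ vanishes identically on the line $\R a^\perp$. We can thus choose $O(R)$ points of this line, with $\sigma_b\ne0$, at which evaluation is injective on the remaining space of functions $g_c$. Every $\sigma_a\sigma_bg_c$ vanishes at these points, so unit weights satisfy Assumption \ref{asslayers}(ii). Singularity at these points forces $g_c=0$, which gives (iii).

Proposition \ref{proplayers} now yields a regular rule. By (\ref{eqcount}), its number of nodes is at most
\[
R^2+\frac{A_0}{\det H}+O(R)=\frac{\sqrt3/2+A_0}{\det H}+O(R)=\frac{\pi}{3\det H}+O(R).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{corflat}]
Repeat the rule of Theorem \ref{thflat} with period lattice $\Pi$, and multiply its weights by $\det\Pi=4\pi^2/\det H$. The density of nodes is at most $|K|/(12\pi^2)+O(1/R)$. Let $\delta$ be the covering radius of $H$, put $K'=(1-2\delta)K$, and define $T'$ like $T$ with $K'$ in place of $K$. For $|p|\le\delta$, Poisson summation gives
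\[
Z_p(x):=\det\Pi\sum_{v\in\Pi}(g\,e_{-p})(x+v)=\sum_{k\in H}\hat g(p+k)e_k(x).
\]
The set $K$ is convex and contains the closed disk of radius $1/2$, so $k\notin K$ implies $p+k\notin K'$. The terms with $k\notin K$ therefore add up to a function of $C^1$ norm at most $CT'(g)$.

Applying the rule to $Z_0$ gives (\ref{eqexact}) with $T'$. By regularity and equivalence of norms on $V(H)$, for $k\in H\cap K$,
\[
|\hat g(p+k)|\le C\sum_i\bigl(|Z_p(x_i)|+|\nabla Z_p(x_i)|\bigr)+CT'(g)
\le C\sum_y\bigl(|g(y)|+|\nabla g(y)|\bigr)+CT'(g),
\]
where $x_i$ runs over the original nodes and $y$ over all their translates. Every point of $K'$ has the form $p+k$ with such $p$ and $k$. Fourier inversion gives (\ref{eqstable}) with $T'$. Finally, multiply the nodes by $1-2\delta$ and the weights by $(1-2\delta)^2$. This replaces $T'$ by $T$, and the density is as asserted for large $R$.
\end{proof}

\subsection{Surfaces and planar domains}

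\begin{proof}[Proof of Lemma \ref{lemcharts}]
Suppose first that $\X$ is a closed surface, and fix a small $\delta>0$. Triangulate $\X$ finely and thicken the triangles slightly. Slightly rescaled normal coordinates give charts with $\|D\Phi_j\|\le1-\delta$ and $\sum_j|U_j|\le(1+O(\delta))\operatorname{area}(\X)$. Since $|K|=\pi$, this is the required area bound.

Work in one chart, with coordinate $y$, and let $|k|_y$ be the dual Riemannian norm. Then $|k|_y\ge|k|/(1-\delta)$. Let $\phi$ be an $L^2$-normalized eigenfunction with eigenvalue $\nu\le t(t+1)$. For $|k|\ge t$ and large $t$, we have $|k|_y^2-\nu\ge\delta|k|^2$. For $u\in C_c^\infty(U_j)$, the product rule gives
\[
(-\Delta-\nu)\Bigl(\frac{u\,e_{-k}}{|k|_y^2-\nu}\Bigr)=(u-B_ku)\,e_{-k}.
\]
Here $B_k$ is a differential operator with $\|B_ku\|_{C^m}\le C_m|k|^{-1}\|u\|_{C^{m+2}}$ for $u$ supported in a fixed compact set. The left side is orthogonal to $\phi$. Hence, with integrals taken against Riemannian area,
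\[
\int\phi\,u\,e_{-k}=\int\phi\,(B_k^nu)\,e_{-k}=O(|k|^{-n})
\]
for every $n$, uniformly in $\phi$. Take $u$ equal to $\chi$ divided by the Jacobian. Expanding $f$ in its $O(t^2)$ eigenfunctions and using $|k|\ge t$ proves the estimate.

In the planar cases we may apply an affine map. The map $x\mapsto(x_1,x_2)$ sends the unit sphere onto the disk, and the open upper hemisphere diffeomorphically onto its interior. The map $x\mapsto(x_1^2,x_2^2)$ sends the sphere of radius $2$ onto a triangle, and an open octant diffeomorphically onto its interior. In both cases, $V_t$ pulls back into the span of eigenfunctions with eigenvalue at most $t(t+1)$. The hemisphere and the octant both have area $2\pi=4\pi\Lambda$. We apply the preceding argument to charts inside them that cover the preimage of $F$.

For $[-1,1]^2$, use the single chart
\[
\Phi(y)=\bigl(\cos((1-\delta)y_1),\cos((1-\delta)y_2)\bigr),\qquad U=(0,\pi/(1-\delta))^2.
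\]
Then $|K||U|=4\pi^2\Lambda/(1-\delta)^2$. The function $f\circ\Phi$ is a sum of $O(t^2)$ exponentials, with coefficients bounded by $\|f\|_\infty$ and frequencies in $(1-\delta)t\overline K$. These frequencies are at distance at least $\delta|k|/\sqrt2$ from any $k\notin tK$. The estimate follows from the rapid decay of $\hat\chi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmain}]
Write $\|\cdot\|$ for the norm of $L^2(\mu)$, and $O(t^{-\infty})$ for a quantity that is $O(t^{-A})$ for every $A$. Fix $\varepsilon>0$. Constants may depend on $\varepsilon$, $\X$ and $\omega$, and $t$ is large. We use two standard facts.

First,
\begin{equation}\label{eqinverse}
\|f\|_{C^2(\X)}\le t^C\|f\|\qquad(f\in V_t).
\end{equation}
This follows from Sobolev embedding on closed surfaces, and from the Markov and Nikolskii inequalities on planar domains.

Second, each planar domain has a positive product rule $Q_t$ of degree $3t$ for area, with $O(t^2)$ interior nodes (\citet{stroud}). It is built from Gauss--Jacobi nodes and equally spaced angles, in Cartesian, polar or conical coordinates. Gauss--Jacobi nodes have the arcsine law as their limiting distribution. Hence there is a compact $F\subset\X^\circ$ outside which $Q_t$ has at most $\varepsilon t^2$ nodes. By Jackson's theorem, a fixed smooth function $\psi$ is within $O(t^{-\infty})$ of a polynomial of degree $t$, so
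\begin{equation}\label{eqjackson}
Q_t(\psi P)=\int\psi P\,dx+O(t^{-\infty})\|P\|_\infty\qquad(P\in V_{2t}).
\end{equation}
On a closed surface, take $F=\X$ and omit all terms with index $0$ below.

\emph{The initial rule.} Take charts $\Phi_j$, $j\ge1$, from Lemma \ref{lemcharts} and a set $Y$ from Corollary \ref{corflat}. Choose a smooth partition of unity $\psi_0+\sum_{j\ge1}\psi_j=1$ on $\X$, where $\psi_0$ vanishes on $F$ and $\psi_j$ has compact support in $\Phi_j(U_j)$. Let $u_j\in C_c^\infty(U_j)$ be $(\psi_j\omega)\circ\Phi_j$ times the Jacobian of $\Phi_j$. The initial rule has two kinds of nodes:
\begin{itemize}
\item the chart nodes $\Phi_j(y/t)$, with weights $t^{-2}w_yu_j(y/t)$, for $y\in Y$ with $u_j(y/t)>0$;
\item the nodes of $Q_t$ at which $\psi_0>0$, with their weights multiplied by $\psi_0\omega$.
\end{itemize}
Denote these nodes and weights by $x_i$ and $w_i$. Their number is at most
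\begin{equation}\label{eqtotal}
\Bigl((1+\varepsilon)\frac{|K|}{12\pi^2}\sum_j|U_j|+\varepsilon+o(1)\Bigr)t^2
\le\Bigl((1+\varepsilon)^2\frac\Lambda3+\varepsilon+o(1)\Bigr)t^2.
\end{equation}
For $f\in V_t$ and fixed $\chi\in C_c^\infty(U_j)$, Lemma \ref{lemcharts} and (\ref{eqinverse}) show that $g(y)=\chi(y/t)f(\Phi_j(y/t))$ has $T(g)=O(t^{-\infty})\|f\|$. Taking $\chi=u_j$ in (\ref{eqexact}) and using (\ref{eqjackson}), we get
\begin{equation}\label{eqerror}
\Bigl|\sum_iw_if(x_i)-\int f\,d\mu\Bigr|=O(t^{-\infty})\|f\|.
\end{equation}
In particular, the total weight is bounded.

\emph{Conditioning.} Define $\E$ by (\ref{eqgram}), computing the gradient at a chart node in its own chart and omitting the gradient term at the nodes of $Q_t$. Let $(\chi_j)_{j\ge0}$ be a smooth partition of unity on $\X$ subordinate to the sets $\{\psi_j>0\}$. For $j\ge1$, the nodes of chart $j$ in the support of $\chi_j$ have weights at least $t^{-2}/C$. Inequality (\ref{eqstable}) with $\chi=\chi_j\circ\Phi_j$ and the Cauchy--Schwarz inequality give
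\[
\|\chi_jf\|_\infty\le t^C\E(f,f)^{1/2}+O(t^{-\infty})\|f\|.
\]
Since $\chi_0^2\le C\psi_0$, (\ref{eqjackson}) with $P=f^2$ gives
\[
\|\chi_0f\|^2\le C\E(f,f)+O(t^{-\infty})\|f\|^2.
\]
Adding the norms and absorbing the remainders, we obtain
\begin{equation}\label{eqgap}
\E(f,f)\ge t^{-C}\|f\|^2\qquad(f\in V_t).
\end{equation}

\emph{Correction.} For small $\lambda\in V_t$, apply (\ref{eqfoc}): multiply each weight by $1+\lambda(x_i)$, and move each chart node by $\nabla\lambda$ in its chart. The nodes of $Q_t$ stay fixed. Let $\Psi(\lambda)\in V_t$ represent the error functional of the resulting rule with respect to the inner product of $L^2(\mu)$.

By (\ref{eqerror}), $\|\Psi(0)\|=O(t^{-\infty})$. The derivative $M=D\Psi(0)$ is the operator of the form $\E$, so $\|M^{-1}\|\le t^C$ by (\ref{eqgap}). Let $A$ be a large constant and $\|\lambda\|\le t^{-A}$. By (\ref{eqinverse}), the weights remain positive and the chart nodes remain in fixed compact subsets of their charts. By (\ref{eqinverse}) and the bound on the total weight, $\|D\Psi(\lambda)-M\|\le t^C\|\lambda\|$, with $C$ independent of $A$.

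For $A>2C$ and large $t$, the map $\lambda\mapsto\lambda-M^{-1}\Psi(\lambda)$ therefore has Lipschitz constant at most $1/2$ on this ball and moves its center by at most $t^{-A}/2$. It has a fixed point, at which $\Psi=0$. This gives a rule satisfying (\ref{eqrule}), with positive weights, interior nodes and the count (\ref{eqtotal}). Letting $\varepsilon\to0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thlower}]
Fix $t$ and $N<D_t/3$. Consider the set of functionals $f\mapsto\sum_{i\le N}w_if(x_i)$ on $V_t$, with $w_i\ge0$ and $x_i\in\X$. It is closed, because $\X$ is compact and $1\in V_t$. It is a null set in $V_t^*$, being a smooth image of $3N$ parameters. The linear map sending $\omega\in C^\infty(\X)$ to $f\mapsto\int f\omega\,dx$ is continuous and onto $V_t^*$, hence open. The preimage of our set is thus closed and nowhere dense. The complement of the union of these preimages over $t$ and $N$ is residual in the open set of positive densities. The limit follows from Theorem \ref{thmain}.
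\end{proof}

\begin{proof}[Proof of Corollary \ref{corwaring}]
On the round projective plane, $V_{2k}$ consists of the even spherical polynomials of degree at most $2k$, and $D_{2k}=(k+1)(2k+1)$. Apply the rule of Theorem \ref{thmain} to $x\mapsto(v\cdot x)^{2k}$, for $v\in\R^3$. By rotation invariance, $\sum_iw_i(v\cdot x_i)^{2k}=C_k|v|^{2k}$ with $C_k>0$. The forms $(w_i/C_k)^{1/2k}\,v\cdot x_i$ give the representation, and they are the coordinates of the embedding.
\end{proof}

\end{document}
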